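\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cm}{\mathbb{C}}
\newcommand{\Rm}{\mathbb{R}}
\newcommand{\Zm}{\mathbb{Z}}
\newcommand{\x}{\mathrm{x}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\Ran}{\operatorname{Ran}}

\title{Inversion of the attenuated geodesic X-ray transform on all simple surfaces, and a counterexample to the invertibility of $Id+W^2$}
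\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Known explicit inversion formulas for the attenuated geodesic X-ray transform on a simple surface require the Pestov--Uhlmann operator $Id+W^2$ to be invertible, and this was conjectured to be always the case. We disprove the conjecture with a real-analytic simple metric on the disk. We also remove the requirement. On every simple surface, and for every smooth scalar or matrix attenuation, we give filtered backprojection formulas for functions, for vector fields where the attenuation is invertible, and for tensors modulo gauge. The filter is a series of two explicit projections on the boundary, and it converges geometrically in every Sobolev norm.
\end{abstract}

\section{Introduction}

This article concerns the explicit inversion of attenuated X-ray transforms in two dimensions. Let $(M,g)$ be a \emph{simple} surface: compact, non-trapping, with strictly convex boundary and no conjugate points. Let $SM$ be its unit circle bundle and $X$ the geodesic vector field. With $\nu_\x$ the inner unit normal, put $\mu(\x,v)=g(\nu_\x,v)$ on $\partial SM$ and $\partial_\pm SM=\{\pm\mu>0\}$. An \emph{attenuation} is a function $a(\x,v)=\Phi(\x)+A_\x(v)$, where $\Phi$ is a smooth function and $A$ a smooth one-form, both with values in $\Cm^{n\times n}$. For $F\in C^\infty(SM,\Cm^n)$, the attenuated transform is $I_aF=u|_{\partial_+SM}$, where
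\begin{equation}\label{eq:transport}
Xu+au=-F\quad (SM),\qquad u|_{\partial_-SM}=0 .
\end{equation}
The classical case is $n=1$, $A=0$, with $F$ a function on $M$ (emission tomography) or a vector field (Doppler tomography). We write $I_0$ for the unattenuated transform of functions on $M$.

In the Euclidean plane, the scalar problem was solved by Arbuzov, Bukhgeim and Kazantsev \cite{ABK} and by Novikov \cite{Nov}, and in fan-beam form by Kazantsev and Bukhgeim \cite{KB}. On simple surfaces, injectivity is due to Salo and Uhlmann \cite{SU} for scalar attenuations, and was extended to matrix attenuations in \cite{PSU12,PS}. Bohr and Paternain \cite{BP} then proved, by a Nash--Moser argument, that matrix holomorphic integrating factors exist.

Explicit formulas in variable curvature go back to the identity of Pestov and Uhlmann \cite{PU04}. In the notation of \cite{Mon16}, it reads
\begin{equation}\label{eq:PU}
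f+W^2f=\frac1{8\pi}I_\perp^\star A_+^\star HA_-I_0f ,
\end{equation}
where the right side is a filtered backprojection and $W$ is a smoothing operator. The operator $W$ is a contraction near constant curvature \cite{Kri,GM}. Assuming that $Id+W^2$ is invertible, Monard \cite{Mon16} constructed holomorphic integrating factors and inverted $I_a$ over functions and vector fields, for real scalar $a=\Phi$. Assylbekov, Monard and Uhlmann \cite{AMU} treated complex attenuations and sums of functions and one-forms, with formulas that are exact once the unattenuated transforms can be inverted. For matrix connections, Monard and Paternain \cite{MP} obtained Fredholm equations, solved by Neumann series under smallness assumptions. Whether $Id+W^2$ is invertible on every simple surface is left open in \cite{Mon16}, and a positive answer is stated as a conjecture in \cite[Section 2]{MP}.

Our first result (Theorem \ref{thm:inversion}) is an inversion formula that needs no such hypothesis. In $L^2(\partial SM)$, let $E$ be the orthogonal projection onto traces of solutions of $Xh+ah=0$, and let $\Pi^\pm$ be the projections onto positive and negative Fourier modes in $v$. All three are explicit. If $\cD$ denotes $I_af$ extended by zero, then
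\begin{equation}\label{eq:intro}
f=-\eta_-^a\,(h^\sharp)_1,\qquad h=\sum_{k\ge1}\big[(E\Pi^+)^k-(E\Pi^-)^k\big](Id-E)\,\cD .
\end{equation}
Here $h\mapsto(h^\sharp)_1$ is an attenuated backprojection and $\eta^a_-$ is a Cauchy--Riemann operator. The series converges geometrically for every simple metric and every attenuation, and no integrating factor has to be computed. Similar formulas hold for vector fields and tensors.

Splitting a transport solution into a fiberwise holomorphic part and a part constant along geodesics is the idea of \cite{KB,Mon16,AMU}. We carry out this splitting by von Neumann's alternating projections, and the new point is that the relevant subspaces meet at a positive angle. The existence theorem of \cite{BP} enters the proof but not the formula.

Our second result (Theorem \ref{thm:counter}) is that the conjecture is false. The surfaces covered by \cite{Mon16} therefore form a strict subset of the simple ones, and \eqref{eq:PU} does not always determine $f$. We also show that the conjecture does hold for rotation-invariant metrics, and that the spectral radius of $W$ never exceeds $\sqrt3$. We do not know whether this constant is sharp, and we do not estimate the ratio of the series \eqref{eq:intro} in geometric terms.

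\paragraph{Outline.} Section \ref{sec:prelim} fixes notation and proves the closed range property on which the inversion rests. Section \ref{sec:inversion} contains the reconstruction formulas. Section \ref{sec:W} constructs the counterexample, up to a second variation computed in Appendix \ref{sec:app}.

\section{Notation, preliminaries and the unattenuated case}\label{sec:prelim}

\subsection{Geometry of the unit circle bundle}

Let $V$ generate the rotation of the fibers, and put $X_\perp=[X,V]$ and $\eta_\pm=\frac12(X\pm iX_\perp)$. Functions on $SM$ or $\partial SM$ have expansions $u=\sum u_k$ with $Vu_k=iku_k$. We say that $u$ \emph{has modes $\ge\ell$} if $u_k=0$ for $k<\ell$, and that $u$ is \emph{holomorphic} if it has modes $\ge0$. \emph{Even} and \emph{odd} refer to $v\mapsto-v$. We have $a=a_{-1}+a_0+a_1$ and
\[
X+a=\eta_-^a+a_0+\eta_+^a,\qquad \eta_\pm^a:=\eta_\pm+a_{\pm1},
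\]
where $\eta_\pm^a$ shifts modes by $\pm1$. We set $Ju_k=\operatorname{sign}(k)u_k$, so that $J=iH$ with $H$ the fiberwise Hilbert transform.

On $\partial SM$ we use the arclength $\beta$ and the oriented angle $\theta$ from $\nu_\x$ to $v$. Thus $\mu=\cos\theta$. Unless stated otherwise, $L^2(\partial SM)$ refers to $d\beta\,d\theta$. The scattering relation $\alpha:\partial SM\to\partial SM$ exchanges the two ends of each maximal geodesic, and we write $Su=u\circ\alpha$. A \emph{first integral} is a solution of $Xh=0$. We use the following known facts; see \cite{PSUbook} for the first three.

\begin{itemize}
\item[(F1)] $\alpha$ is a smooth involution which commutes with $v\mapsto -v$ and preserves $|\mu|\,d\beta\,d\theta$. The exit time satisfies $\tau\le C\mu$ on $\partial_+SM$. Every smooth $h$ with $Sh=h$ is the trace of a unique smooth first integral \cite{PU05}.
\item[(F2)] $I_0$ is injective on $C^\infty(M)$ \cite{Muk}. Every $\phi\in C^\infty(M)$ is the average $w_0$ of a smooth first integral $w$ \cite{PU05}.
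\item[(F3)] Let $u^f$ solve \eqref{eq:transport} with $a=0$ and $F=f(\x)$, and put $Wf=(X_\perp u^f)_0$. Then $W$ has a smooth kernel on $M\times M$, given by an explicit expression in Jacobi fields \cite{PU04}. In particular $W$ is compact on $L^2(M)$, and it varies continuously in norm as the simple metric varies in $C^\infty$.
\item[(F4)] If $a\in C^\infty(SM,\Cm^{n\times n})$ has modes $\ge-1$, there is $G\in C^\infty(SM,GL(n,\Cm))$ with $XG+aG=0$ and with $G$ and $G^{-1}$ holomorphic \cite[Theorem 1.3]{BP}.
\end{itemize}

We also recall a fact about orthogonal projections $E,\Pi$ onto two closed subspaces of a Hilbert space \cite[Chapter 9]{Deu}. If $P_\cap$ is the projection onto the intersection, then
\begin{equation}\label{eq:angle}
\text{the sum of the two subspaces is closed}\iff \|E\Pi E-P_\cap\|<1 .
\end{equation}

\subsection{Holomorphic solutions of transport equations}

Take $n=1$ in (F4). The function $G$ has winding number zero on each fiber, so it has a smooth holomorphic logarithm. Hence $Xw=-F$ has a smooth holomorphic solution whenever $F$ has modes $\ge-1$.

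Following \cite{PSU13}, choose a unimodular function $e_1$ on $SM$ with $Ve_1=ie_1$. The function $Xe_1/e_1$ has modes $\pm1$, so $Xw=-Xe_1/e_1$ has an even holomorphic solution. Then $\zeta=e_1e^w$ is an odd first integral without zeros. With $G$ from (F4),
\begin{equation}\label{eq:shift}
u\mapsto G\zeta^ku\quad\text{intertwines $X$ with $X+a$, and maps modes $\ge\ell$ onto modes $\ge\ell+k$,}
\end{equation}
both on $SM$ and on $\partial SM$.

\begin{lemma}\label{lem:holo}
Let $a$ be an attenuation and $\ell\in\Zm$.
\begin{itemize}
\item[(i)] If $F$ is smooth with modes $\ge\ell-1$, then $Xu+au=-F$ has a smooth solution with modes $\ge\ell$.
\item[(ii)] If $h$ is smooth, $Xh+ah=0$, and $h|_{\partial SM}$ has modes $\ge\ell$, then $h$ has modes $\ge\ell$ on $SM$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:shift} we may assume $a=0$ and $n=1$, and choose $\ell$ freely. For $\ell=0$, (i) was observed above.

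For (ii) take $\ell=1$. The odd part of $h$, and its even part divided by $\zeta$, are odd first integrals whose traces have modes $\ge1$. So we may assume that $h$ is odd. Then $h^-=\sum_{k<0}h_k$ vanishes on $\partial SM$, and $Xh^-=\eta_+h_{-1}$ is a function on $M$. This function lies in the kernel of $I_0$, so it vanishes by (F2). Hence $h^-=0$.
\end{proof}

\subsection{The unattenuated transform seen from the boundary}

Let $\cO$ be the space of odd scalar functions in $L^2(\partial SM)$. Put $\Lambda_\pm=\frac12(Id\pm S)$ and $\cO_\pm=\Lambda_\pm\cO$. Elements of $\cO_+$ are called \emph{invariant}, and those of $\cO_-$ \emph{anti-invariant}. Define
\[
T=\Lambda_-J|_{\cO_-},\qquad P=\Lambda_-J|_{\cO_+},\qquad Q=\Lambda_+J|_{\cO_-}.
\]
Up to constants, $P$ is the boundary operator of \cite{PU04} and $T$ is the operator $C_-$ of \cite{MM}. Since $J^2=Id$ on $\cO$,
\begin{equation}\label{eq:PQ}
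Id-T^2=PQ\qquad\text{on }\cO_- .
\end{equation}
Let $Uf\in\cO_-$ be equal to $\frac12I_0f$ on $\partial_+SM$. The bound $\tau\le C\mu$ and Santal\'o's formula show that $U:L^2(M)\to\cO_-$ is bounded. Let $\cR$ be the closure of $U(C^\infty(M))$. Part (i) below restates the computations of \cite{PU04}.

\begin{proposition}\label{prop:boundary}
On a simple surface:
\begin{itemize}
\item[(i)] $TU=iUW$, and $P$ maps the smooth elements of $\cO_+$ onto $U(C^\infty(M))$;
\item[(ii)] $T$ preserves $\cR$, and $T^2|_\cR$ is compact with range in $U(C^\infty(M))$;
\item[(iii)] $\Ran P=\cR$.
\end{itemize}
\end{proposition}

\begin{proof}
{\bf Proof of (i).} If $u$ is smooth and odd and $Xu=-f$ with $f\in C^\infty(M)$, then
\begin{equation}\label{eq:comm}
\Lambda_-(u|_{\partial SM})=Uf,\qquad XJu=\eta_-u_1-\eta_+u_{-1}=-i(X_\perp u)_0 .
\end{equation}
Subtracting from $u$ the first integral with trace $\Lambda_+(u|_{\partial SM})$ gives a smooth solution with trace $Uf$. This is the odd part of $u^f$. Applied to it, \eqref{eq:comm} gives $TUf=U(iWf)$. Applied to a smooth odd first integral $w$, it gives $Pw=U(i(X_\perp w)_0)$.

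Conversely, given $f$, let $u^+$ and $u^-$ be odd solutions of $Xu=-f$ with modes $\ge1$ and $\le-1$ respectively. Then $w=\frac12(u^+-u^-)$ is a first integral and $XJw=-f$. So $Pw=Uf$.

{\bf Proof of (ii).} Let $\phi\in L^2(M)$. By (F3) and (F2), $W^\star\phi=w_0$ for a smooth first integral $w$. Santal\'o's formula gives
\[
|(Wf,\phi)|=\frac1{2\pi}\Big|\int_{\partial_+SM}I_0f\;\overline w\,\mu\,d\beta\,d\theta\Big|\le C_\phi\|Uf\| .
\]
By the uniform boundedness principle, $\|Wf\|\le C\|Uf\|$. So there is a bounded $B:\cR\to L^2(M)$ with $BU=iW$. Then $T|_\cR=UB$ and $T^2|_\cR=iUWB$, and (ii) follows from (F3).

{\bf Proof of (iii).} Smooth functions are dense in $\cO_+$, so by (i) $\Ran P$ is a dense subspace of $\cR$. By \eqref{eq:PQ} it contains $(Id-T^2)\cR$, which by (ii) is closed and of finite codimension in $\cR$. Hence $\Ran P$ is closed.
\end{proof}

\section{Inversion of the attenuated ray transform over functions, vector fields and tensors}\label{sec:inversion}

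\subsection{Holomorphic solutions by alternating projections}

Let $\Gamma$ be the transport matrix on $\partial SM$, characterized by $h\circ\alpha=\Gamma h$ for all solutions of $Xh+ah=0$. It is smooth, since $\Gamma=(G\circ\alpha)G^{-1}$. For scalar $a=\Phi$ it equals $e^{-I_0a}$ on $\partial_+SM$. Put
\[
\cI_a=\{h\in L^2(\partial SM,\Cm^n):\ Sh=\Gamma h\}.
\]
For $h\in\cI_a$, let $h^\sharp$ be the solution of $Xh^\sharp+ah^\sharp=0$ with trace $h$. By (F1) applied to $G^{-1}h$, it is smooth when $h$ is.

The Jacobian of $\alpha$ is the smooth positive function $j=|\mu|/|\mu\circ\alpha|$. For $h\in\cI_a$ we have $2\|u-h\|^2=\int(|u-h|^2+j|Su-\Gamma h|^2)$, and the pointwise minimizer of the integrand lies in $\cI_a$. So the orthogonal projection onto $\cI_a$ is
\begin{equation}\label{eq:E}
Eu=N^{-1}\big(u+j\,\Gamma^*(u\circ\alpha)\big),\qquad N:=Id+j\,\Gamma^*\Gamma .
\end{equation}
Let $\Pi_\ell^+$ and $\Pi^-_\ell$ be the projections onto modes $\ge\ell$ and modes $\le-\ell$, and abbreviate $\Pi^\pm=\Pi_1^\pm$. Define
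\begin{equation}\label{eq:B}
\cB_\ell^\pm=\sum_{k=0}^\infty(E\Pi_\ell^\pm)^k(Id-E).
\end{equation}
Finally, let $\cD_aF$ denote $I_aF$ extended by zero to $\partial SM$.

\begin{theorem}\label{thm:series}
Let $(M,g)$ be simple, $a$ an attenuation and $\ell\in\Zm$. There is $q<1$ such that for all $s\ge0$ and $k\ge0$,
\begin{equation}\label{eq:rate}
\|(E\Pi_\ell^\pm)^k(Id-E)\|_{H^s(\partial SM)\to H^s(\partial SM)}\le C_s\,q^k .
\end{equation}
For smooth $F$, the function $(Id-E)\cD_aF$ is smooth. If $F$ has modes $\ge\ell-1$, then $\cB^+_\ell\cD_aF$ is the trace of a smooth solution of $Xu+au=-F$ with modes $\ge\ell$. If $F$ has modes $\le1-\ell$, then $\cB_\ell^-\cD_aF$ is the trace of a smooth solution with modes $\le-\ell$.
\end{theorem}

\begin{proof}
By complex conjugation it suffices to treat the sign $+$. Write $\Pi=\Pi^+_\ell$ and $\cH_\ell=\Ran\Pi$.

{\bf Step 1: the sum $\cI_a+\cH_\ell$ is closed.} By \eqref{eq:shift} we may assume $a=0$, $n=1$ and $\ell=1$. Both subspaces then split into odd and even parts, and multiplication by $\zeta$ carries the odd parts onto the even parts. So we may work in $\cO$, where $\Pi=\frac12(Id+J)$ and $E$ projects onto $\cO_+$.

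For $w\in\cO_+$ we have $(Id-E)\Pi w=\frac12(Id-E)Pw$. The operator $Id-E$ maps $\cO_-$ isomorphically onto $\cO_+^\perp$. By Proposition \ref{prop:boundary}(iii), $P'=(Id-E)\Pi E$ therefore has closed range. Now $P'^*P'=K-K^2$ with $K=E\Pi E$. So the spectrum of $K-K^2$ does not accumulate at $0$, and that of $K$ does not accumulate at $1$. The claim follows from \eqref{eq:angle}.

Return to general $a$ and $\ell$. By \eqref{eq:angle}, $c:=\|E\Pi E-P_\cap\|<1$. Since $P_\cap E\Pi(Id-E)=0$,
\begin{equation}\label{eq:L2rate}
\|(E\Pi)^k(Id-E)\|_{L^2\to L^2}\le c^{k-1},\qquad k\ge1 .
\end{equation}

{\bf Step 2: polynomial growth in Sobolev spaces.} The map $(\beta,\beta\circ\alpha):\partial SM\to\partial M\times\partial M$ is a local diffeomorphism. Indeed, $\partial_\theta(\beta\circ\alpha)$ is nonzero where $\mu\ne0$ because there are no conjugate points. Where $\mu=0$, its modulus is $2$ divided by the geodesic curvature of $\partial M$. Let $Z_1,Z_2$ be the lifts of the two coordinate vector fields. They frame $\partial SM$, they are exchanged by $\alpha$, and each has the form $c_1\partial_\beta+c_2(\beta,\theta)\partial_\theta$ with $c_1$ constant.

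Call an operator \emph{regular} if it and all its iterated commutators with $Z_1,Z_2$ are bounded on $L^2$. Regular operators form an algebra which contains the smooth multipliers and is stable under conjugation by $S$. The commutator $[Z_i,\Pi]=[c_2,\Pi]\partial_\theta$ acts on each fiber by a kernel that is smooth in $(\beta,\theta,\theta')$, and further commutators preserve this property. So $\Pi$ is regular, and so is
\[
L=N^{-1}\big(\Pi+j\,\Gamma^*\,S\Pi S\,\Gamma\big).
\]
For $h\in\cI_a$ we have $S(\Gamma h)=h$, so $Lh=E\Pi h$ by \eqref{eq:E}. Moreover
\[
(NLu,u)=\|\Pi u\|^2+\|\Pi S(\Gamma u)\|^2,\qquad (Nu,u)=\|u\|^2+\|S(\Gamma u)\|^2 .
\]
Thus $L$ is a self-adjoint contraction for the inner product $(N\cdot,\cdot)$, and its powers are uniformly bounded on $L^2$.

A $d$-fold commutator of $L^k$ is a sum of $k^d$ terms. Each is a product of at most $d$ iterated commutators of $L$ and at most $d+1$ powers of $L$. Hence $\|L^k\|_{H^d\to H^d}\le C_d(1+k)^d$. As $E$ and $\Pi$ preserve $H^d$, the same bound holds for $(E\Pi)^k(Id-E)=L^{k-1}E\Pi(Id-E)$. Interpolating with \eqref{eq:L2rate}, with $d$ large compared to $s$, gives \eqref{eq:rate} for any $q\in(c,1)$.

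{\bf Step 3: the sum of the series.} If $u$ is any smooth solution of $Xu+au=-F$, its trace $\underline u$ differs from $\cD_aF$ by an element of $\cI_a$. Such a $u$ exists: split $F$ into its negative and nonnegative modes and use Lemma \ref{lem:holo}(i) and its conjugate. So $(Id-E)\cD_aF=(Id-E)\underline u$ is smooth, and by \eqref{eq:rate} so is $\cB_\ell^+\cD_aF$.

If $F$ has modes $\ge\ell-1$, choose $u$ with modes $\ge\ell$. Then $(Id-E)\underline u=(Id-E\Pi)\underline u$, and the series telescopes:
\[
\cB_\ell^+\cD_aF=\underline u-\lim_{k\to\infty}(E\Pi)^k\underline u=\underline u-h,\qquad h=P_\cap\underline u\in\cI_a\cap\cH_\ell .
\]
The function $h$ is smooth, so $h^\sharp$ has modes $\ge\ell$ by Lemma \ref{lem:holo}(ii). The required solution is $u-h^\sharp$.
\end{proof}

\subsection{Reconstruction formulas}

We say that $F$ has \emph{degree $\le m$} if $F_k=0$ for $|k|>m$. Such functions are the sums of symmetric tensors of order at most $m$.

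\begin{theorem}\label{thm:inversion}
Let $(M,g)$ be any simple surface and $a$ any attenuation. Let $F\in C^\infty(SM,\Cm^n)$ have degree $\le m$, and compute from the data
\[
h=\Big(\big(\cB^+_{1-m}-\cB^-_{1-m}\big)\cD_aF\Big)^\sharp .
\]
\begin{itemize}
\item[(i)] If $m=0$, so that $F=f$ is a function on $M$, then $f=-\eta_-^ah_1$.
\item[(ii)] If $m=1$ and $F=F_{-1}+F_1$ is a vector field, then on the open set where $a_0$ is invertible,
\[
F_{-1}=\eta_-^a\big(a_0^{-1}\eta_-^ah_1\big),\qquad F_1=\eta_+^a\big(a_0^{-1}\eta_-^ah_1+h_0\big).
\]
\item[(iii)] If $m\ge1$, let $\tilde p$ be any smooth function of degree $\le m-1$ with trace $\sum_{|k|<m}(\cB^+_{1-m}\cD_aF)_k$. Then
\[
F=-(X+a)\Big(\tilde p+\sum_{k\ge m}h_k\Big)+(X+a)p
\]
for some smooth $p$ of degree $\le m-1$ with $p|_{\partial SM}=0$. The last term lies in the kernel of $I_a$.
\end{itemize}
\end{theorem}

\begin{proof}
By Theorem \ref{thm:series}, $\cB^\pm_{1-m}\cD_aF$ are the traces of smooth solutions $u^\pm$ of $Xu+au=-F$, where $u^+$ has modes $\ge1-m$ and $u^-$ has modes $\le m-1$. Hence $h=u^+-u^-$, and $h_k=u^+_k$ for $k\ge m$.

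For $m=0$, mode $0$ of the equation for $u^+$ is $\eta^a_-u_1^+=-f$. This is (i).

For (ii), modes $0$ and $-1$ of the equation for $u^+$, and mode $1$ of the equation for $u^-$, read
\[
\eta_-^ah_1+a_0u^+_0=0,\qquad \eta_-^au_0^+=-F_{-1},\qquad \eta_+^a(u_0^+-h_0)=-F_1 .
\]
It remains to eliminate $u_0^+$.

For (iii), take $p=\tilde p-\sum_{|k|<m}u_k^+$.
\end{proof}

\begin{remark}
The terms $k=0$ of the two series cancel, so their partial sums lie in $\cI_a$. The map $h\mapsto h^\sharp$ is continuous in the $C^\infty$ topologies, by the open mapping theorem. Truncating after $k$ terms therefore changes the reconstruction in (i) by $O(q^k)$ in every $C^d(M)$ norm.

The formula also gives a stability estimate with a finite loss of derivatives. For $a=0$, no such estimate holds in the presence of interior conjugate points \cite{MSU}. So a result of this kind cannot extend to all non-trapping surfaces.
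\end{remark}

The other objects constructed conditionally in \cite{Mon16} are now available too. For $a=0$ and $h\in\cI_0$, the backprojections are $I_0^\star h=2\pi(h^\sharp)_0$ and $I_\perp^\star h=-2\pi(X_\perp h^\sharp)_0$.

\begin{corollary}
Let $(M,g)$ be simple, and form $\cB_1^\pm$ and $\cD_0$ with $a=0$. For $\phi\in C^\infty(M)$, the function $\cB_1^+\cD_0\phi$ is the trace of a smooth holomorphic solution of $Xw=-\phi$. Right inverses of $I_\perp^\star$ and $I_0^\star$ are given by
\[
R_\perp\phi=\frac1{4\pi i}(\cB_1^+-\cB_1^-)\cD_0\phi,\qquad
R_0\phi=\frac1{2\pi}\big(\phi+\cB_1^+\cD_0\eta_+\phi+\cB_1^-\cD_0\eta_-\phi\big).
\]
\end{corollary}

\begin{proof}
The first claim is part of Theorem \ref{thm:series}. For $F=\phi$, the first integral $h=u^+-u^-$ has $\eta_+h_{-1}=-\eta_-h_1=\phi$, so $(X_\perp h)_0=-2i\phi$. Finally, if $Xu^\pm=-\eta_\pm\phi$ with $u^+$ of modes $\ge1$ and $u^-$ of modes $\le-1$, then $\phi+u^++u^-$ is a first integral with average $\phi$.
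\end{proof}

\section{A simple surface on which $Id+W^2$ is not invertible}\label{sec:W}

We begin with two positive statements. The first also serves in the construction.

\begin{proposition}\label{prop:positive}
Let $(M,g)$ be simple.
\begin{itemize}
\item[(i)] Suppose that $|\mu\circ\alpha|=|\mu|$, as is the case for rotation-invariant metrics. Then $T$ is a self-adjoint contraction, $\ker(Id-T^2)\perp\cR$, and the spectrum of $iW$ lies in $(-1,1)$.
\item[(ii)] In all cases, the spectral radius of $W$ is at most $\sqrt3$.
\end{itemize}
\end{proposition}

\begin{proof}
If $iWf=\lambda f$ with $\lambda\ne0$ and $f\neq0$, then $f$ is smooth, and $Uf\in\cR$ is a nonzero eigenvector of $T$ with the same eigenvalue.

In case (i), $S$ is unitary. So $\Lambda_\pm$ are orthogonal projections, $T$ is a self-adjoint contraction, and $Q=P^*$. By \eqref{eq:PQ}, $\ker(Id-T^2)=\ker P^*$, which is orthogonal to $\cR$.

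For (ii), note that on odd functions
\begin{equation}\label{eq:Jkernel}
Ju(\theta)=\frac i\pi\,\mathrm{p.v.}\!\int_{-\pi/2}^{\pi/2}\frac{u(\theta')}{\sin(\theta-\theta')}\,d\theta' .
\end{equation}
The substitution $\tilde u(\tan\theta)=u(\theta)\cos\theta$ is an isometry from $L^3(\cos\theta\,d\theta)$ onto $L^3(\Rm)$. It turns $-iJ$ into the Hilbert transform of the line, whose norm on $L^3$ is $\sqrt3$ \cite{Pic}. By (F1), $\Lambda_-$ is a contraction of $L^3(|\mu|\,d\beta\,d\theta)$. Hence $|\lambda|\le\sqrt3$.
\end{proof}

\begin{theorem}\label{thm:counter}
There is a real-analytic simple metric on the closed disk for which $Id+W^2$ and $Id+(W^\star)^2$ have nonzero smooth functions in their kernels. There is also a nonempty $C^\infty$-open set of simple metrics on which the spectral radius of $W$ exceeds $1$.
\end{theorem}

We first build rotation-invariant metrics for which an eigenvalue of $iW$ tends to $-1$. We then push this eigenvalue past $-1$ by breaking the symmetry. The key point is that the perturbation theory stays uniform as the metrics degenerate.

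\subsection{A degenerating family of rotation-invariant metrics}

Let $M$ be the unit disk, with polar coordinates $(\rho,\phi)$. For $0\le r\le1$ put
\[
z=e^{2i\theta},\qquad Y_r=1+rz^6,\qquad s_r(\theta)=\theta-\tfrac17\arg Y_r .
\]
Arguments and powers of $Y_r$ are the principal ones. For $r<1$,
\begin{equation}\label{eq:sprime}
s_r'=\frac17+\frac67\,\frac{1-r^2}{|Y_r|^2}>\frac17 .
\end{equation}
As $r\to1$, the measure $s_r'\,d\theta$ converges weakly, and $s_r\to\theta/7$ smoothly on compact subsets of $(-\frac\pi{12},\frac\pi{12})$. Note that $\sin\frac\pi{12}>\frac14$.

We use the following criterion. \emph{A non-trapping metric on $M$ with strictly convex boundary is simple if $\partial_\theta(\beta\circ\alpha)\ne0$ on $\partial_+SM$.} Indeed, a nonzero normal Jacobi field vanishing at the entry point then does not vanish at the exit point. Its number of zeros is therefore constant on $\partial_+SM$, and short geodesics show that it has no second zero. Sturm's separation theorem excludes all other conjugate pairs.

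\begin{lemma}\label{lem:metrics}
For $r<1$ there is a real-analytic simple metric $g_r=\omega_r(\rho)^2d\rho^2+\rho^2d\phi^2$ with scattering relation
\begin{equation}\label{eq:alphar}
\alpha_r(\beta,\theta)=(\beta+\pi+2s_r(\theta),\ \pi-\theta).
\end{equation}
On $\{\rho\le\frac14\}$, $g_r$ converges in $C^\infty$ to a metric $g_1$ as $r\to1$.
\end{lemma}

\begin{proof}
We use the classical Abel inversion. Write $s_r'(\theta)=\varsigma_r(\cos^2\theta)$, with $\varsigma_r$ analytic on $[0,1]$, and set
\[
\omega_r(\rho)=\frac2\pi\int_{\arcsin\rho}^{\pi/2}\frac{s_r'(\theta)\sin\theta\,d\theta}{\sqrt{\sin^2\theta-\rho^2}}
=\frac2\pi\int_0^{\pi/2}\varsigma_r\big((1-\rho^2)\cos^2\gamma\big)\,d\gamma .
\]
This is an analytic function of $\rho^2$ with $\omega_r>\frac17$ and $\omega_r(0)=1$. So $g_r$ is analytic on $M$. The circles $\rho=\text{const}$ are strictly convex, and $g_r$ is non-trapping.

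A geodesic with Clairaut constant $p\in(0,1)$ sweeps the angle
\[
2\int_p^1\frac{p\,\omega_r(\rho)\,d\rho}{\rho\sqrt{\rho^2-p^2}}=2\int_{\arcsin p}^{\pi/2}s_r'\,d\theta=\pi-2s_r(\arcsin p).
\]
Here we used $\int_p^{p'}\rho^{-1}\big((\rho^2-p^2)(p'^2-\rho^2)\big)^{-1/2}d\rho=\pi/(2pp')$. This gives \eqref{eq:alphar}, and simplicity follows from \eqref{eq:sprime}.

For the convergence, split $s_r'$ by a smooth cutoff whose transition lies in $\frac14<\sin\theta<\sin\frac\pi{12}$. The part near $\theta=0$ converges smoothly, and we use the second expression for $\omega_r$. The other part converges weakly, and in the first expression it is integrated against a kernel that is smooth in $\rho^2$.
\end{proof}

Formula \eqref{eq:alphar} defines unitary involutions $S_r$ for all $r\le1$, and $S_r\to S_1$ strongly as $r\to1$. The functions
\[
p=\sin\theta,\qquad R=\cos6\theta,\qquad \zeta_r=e^{i(\beta+\theta)}Y_r^{-1/7}
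\]
are invariant under $\alpha_r$, while $\mu$ changes sign. Since $Y_1=2z^3R$, we have
\begin{equation}\label{eq:special}
w':=\frac{\zeta_1^{-4}}R=2e^{-4i\beta}zY_1^{-3/7},\qquad w'':=\zeta_1^{10}R=\tfrac12e^{10i\beta}z^2Y_1^{-3/7}.
\end{equation}
These two functions are even, $S_1$-invariant and square integrable, since $\frac37<\frac12$. They have modes $\ge2$ and $\ge4$ respectively.

Let $\cO^m$ consist of the odd functions $e^{im\beta}v(\theta)$, and put
\[
\cZ=\bigoplus_{m\equiv4\ (\mathrm{mod}\ 6)}\cO^m,\qquad c_0=\sin\frac{3\pi}7<1 .
\]
The space $\cZ$ is an eigenspace of the rotation by $\pi/3$. A subscript $-$ denotes the anti-invariant part, and $u^\pm=\Pi^\pm u$.

\begin{lemma}\label{lem:spectrum}
Let $r<1$ be close to $1$.
\begin{itemize}
\item[(i)] For $m\equiv4\pmod 6$ with $m\ne4$, the spectrum of $T$ on $\cO^m_-$ lies in $[-c_0,c_0]\cup\{\pm1\}$.
\item[(ii)] On $\cO_-^4$, $T$ has exactly one eigenvalue $\lambda_r<-c_0$. It is simple, $\lambda_r>-1$, and $\lambda_r\to-1$ as $r\to1$.
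\item[(iii)] Unit eigenvectors $u_r$ for $\lambda_r$ can be chosen to converge to $u_*=\mu\overline{w'}/\|\mu\overline{w'}\|$. Moreover $u_r^+/\|u_r^+\|\to0$ weakly.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf Step 1: reduction to Hankel operators.} For even $m$,
\[
S_r\big(e^{im\beta}v(\theta)\big)=-e^{im\beta}\varphi_m(\theta)\,v(-\theta),\qquad \varphi_m=e^{2ims_r}.
\]
On $\cO_-$ we have $T=-\frac12(JS+SJ)=\Pi^-S\Pi^--\Pi^+S\Pi^+$. On $\cO^m$ these two terms are Hankel operators with smooth symbols, hence compact. If $Tu=\lambda u$ with $u\neq0$, then
\begin{equation}\label{eq:hankel}
\Pi^-Su^-=\lambda u^-,\qquad \Pi^+Su^+=-\lambda u^+ .
\end{equation}
Also, $u^-=0$ forces $\lambda=1$, and $u^+=0$ forces $\lambda=-1$.

We bound these operators by approximating their symbols with holomorphic functions, as in the easy half of Nehari's theorem \cite{Pel}. Let $b=(z^6+r)/(1+rz^6)$. It is a Blaschke product for $r<1$ and equals $1$ for $r=1$. If $k$ is the integer nearest to $m/7$, then $\varphi_m=z^{m-6k}b^ke^{i\gamma}$ with $\gamma=-2(\frac m7-k)\arg Y_r$, so $|\gamma|\le\frac{3\pi}7$. Hence, for all $r\le1$,
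\begin{equation}\label{eq:approx}
\big\|\varphi_m-\cos(\tfrac{3\pi}7)\,z^{m-6k}b^k\big\|_\infty\le c_0 .
\end{equation}

{\bf Step 2: the case $m\ne4$.} For $m=2,8,10,14,16$, the exponent $m-6k$ equals $2,2,4,2,4$. For $m\ge18$ it is at least $(m-18)/7\ge0$. For all these even $m$, the approximant in \eqref{eq:approx} is holomorphic. So $\|\Pi^-S\Pi^-\|\le c_0$ on $\cO^m$, and by conjugation $\|\Pi^+S\Pi^+\|\le c_0$ on $\cO^{-m}$. This covers every index in (i), which follows from \eqref{eq:hankel}.

{\bf Step 3: the case $m=4$.} Here $m-6k=-2$. So $\|\Pi^-Su\|\le c_0\|u\|$ when $u$ has modes $\le-5$, a condition of codimension $2$ in $\Pi^-\cO^4$. The self-adjoint operator $\Pi^-S_r\Pi^-$ thus has at most two eigenvalues outside $[-c_0,c_0]$, counted with multiplicity.

The functions $p\overline{w'}$ and $\mu\overline{w'}$ lie in $\Pi^-\cO^4$, and $S_1$ acts on them by $1$ and $-1$. By strong convergence, $\Pi^-S_r\Pi^-$ has one eigenvalue tending to $1$ and one tending to $-1$. By \eqref{eq:hankel}, $T$ has at most one eigenvalue below $-c_0$, counted with multiplicity. Since $\Lambda_-u_*\to u_*$ and $(T+Id)\Lambda_-u_*\to0$, this eigenvalue exists and tends to $-1$, and we can arrange that $u_r\to u_*$.

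If $\lambda_r=-1$, then $u_r=e^{4i\beta}v$ has only negative modes, and $v(\theta)=\varphi_4v(-\theta)$. This reads $\overline{Y_r}^{\,-4/7}v(\theta)=z^4Y_r^{-4/7}v(-\theta)$. The left side has negative modes and the right side positive modes, so $v=0$, a contradiction.

Finally, let $v_r=u_r^+/\|u_r^+\|$. By \eqref{eq:hankel}, $(S_rv_r,v_r)=-\lambda_r\to1$, so $\|S_rv_r-v_r\|\to0$. Any weak limit of $v_r$ is thus an $S_1$-invariant element of $\Pi^+\cO^4$. For $r=1$ the approximant of $\varphi_4$ is a multiple of $z^{-2}$, so $\|\Pi^+S_1\Pi^+\|\le c_0$ on $\cO^4$. Hence the weak limit is zero.
\end{proof}

\subsection{Breaking the symmetry}

Fix a real function $\chi\in C_c^\infty((0,\frac15))$ and put
\[
\sigma=\chi(\rho)\cos6\phi,\qquad g_{r,t}=e^{2t\sigma}g_r .
\]

\begin{lemma}\label{lem:perturb}
There is $t_0>0$ such that, for $r<1$ close to $1$ and $|t|\le t_0$, the metric $g_{r,t}$ is simple. Its operator $T$ is conjugate, by a map commuting with the rotation by $\pi/3$, to
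\[
T_t=\Lambda_-J_t|_{\cO_-},\qquad \Lambda_-=\tfrac12(Id-S_r).
\]
Here $J_t^2=Id$, $J_0=J$, and $J_t-J$ acts on each fiber by a kernel which is smooth in $(t,\beta,\theta,\theta')$ and converges in $C^\infty$ as $r\to1$. The derivative at $t=0$ is $\dot J=[\xi\partial_\theta,J]$, where $\xi$ is $\pi$-periodic in $\theta$ and
\begin{equation}\label{eq:xi}
\xi\cos\theta=\Big(\partial_\beta-\frac1{2s_r'}\partial_\theta\Big)I_0\sigma\qquad\text{for }|\theta|<\frac\pi2 .
\end{equation}
\end{lemma}

\begin{proof}
Geodesics entering with $|p|\ge\frac15$ miss the support of $\sigma$. A geodesic entering with $|p|<\frac14$ crosses the annulus $\{\rho\ge\frac14\}$, then the disk $\{\rho\le\frac14\}$, then the annulus again. In the disk the metrics converge smoothly, so for small $t$ they are non-trapping and their scattering relations converge smoothly.

A crossing of the annulus preserves the Clairaut constant. The angle it sweeps is half the difference of the angles swept by the corresponding $g_r$-geodesic in $M$ and in the small disk. So this angle also converges smoothly, locally in $|p|<\frac14$.

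It follows that the exit point $\beta'_{r,t}(\beta,\theta)$ converges in $C^\infty$, jointly in $(t,\beta,\theta)$, near $\{|p|\le\frac15\}$. At $t=0$ we have $\partial_\theta\beta'>\frac27$. So $\partial_\theta\beta'>\frac17$ for $|t|\le t_0$, with $t_0$ independent of $r$, and $g_{r,t}$ is simple.

Define $\Psi(\beta,\theta)=(\beta,\psi(\beta,\theta))$ by $\beta'_{r,t}(\beta,\psi)=\beta'_{r,0}(\beta,\theta)$ on $\partial_+SM$, and extend it by $\psi(\beta,\theta+\pi)=\psi(\beta,\theta)+\pi$. This diffeomorphism is the identity for $|p|\ge\frac15$ and converges smoothly as $r\to1$. It matches the geodesics of $g_r$ and $g_{r,t}$ with the same endpoints, so $\alpha_{r,t}\circ\Psi=\Psi\circ\alpha_r$.

Put $J_t=\Psi^*J(\Psi^*)^{-1}$. By \eqref{eq:Jkernel}, the kernel of $J_t-J$ is a constant times
\[
\frac{\partial_\theta\psi(\beta,\theta')}{\sin(\psi(\beta,\theta)-\psi(\beta,\theta'))}-\frac1{\sin(\theta-\theta')},
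\]
in which the poles cancel. Also $\dot J=[\xi\partial_\theta,J]$ with $\xi=\partial_t\psi|_{t=0}$. The boundary distance $d_t(\beta,\beta')$ satisfies $\partial_\beta d_t=\sin\psi$ and $\partial_td_t|_{t=0}=I_0\sigma$. Differentiating the first identity in $t$ gives \eqref{eq:xi}.
\end{proof}

For fixed $r$, the number $\lambda_r$ is a simple isolated eigenvalue of $T_0$ on $\cZ_-$. For small $t$ it continues to an eigenvalue $\lambda_r(t)$ of $T_t$. The next statement is proved in Appendix \ref{sec:app}.

\begin{proposition}\label{prop:second}
We have $\dot\lambda_r(0)=0$, and $\ddot\lambda_r(0)$ has a real limit $\cQ(\chi)$ as $r\to1$. There is $\chi$ with $\cQ(\chi)<0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Fix $\chi$ with $\cQ=\cQ(\chi)<0$. Restrict $T_t$ to $\cZ_-$, and restrict the operator $W_t$ of $g_{r,t}$ to the corresponding eigenspace of the rotation by $\pi/3$. Let $\cR_t$ be the space $\cR$ of $g_{r,t}$, transported by $\Psi^*$ and intersected with $\cZ$.

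Let $\mathcal C$ be the circle of center $-1$ and radius $(1-c_0)/2$. By Lemmas \ref{lem:spectrum} and \ref{lem:perturb}, after decreasing $t_0$, the resolvent of $T_t$ on $\mathcal C$ is bounded uniformly for $|t|\le t_0$ and $r$ near $1$. Let $\cP_t$ be the Riesz projection for $\mathcal C$. Its derivatives in $t$ are bounded in norm uniformly in $r$. Its range is infinite-dimensional, because $-1$ is an eigenvalue of infinite multiplicity.

{\bf Step 1: $iW_t$ has exactly one eigenvalue inside $\mathcal C$.} The space $\cR_t\cap\Ran\cP_t$ is closed and invariant under $T_t$. On it, $T_t$ is bounded below and $T_t^2$ is compact, by Proposition \ref{prop:boundary}(ii). So it is finite-dimensional and equal to its image under $T_t^2$. By Proposition \ref{prop:boundary} and (F2), $\Psi^*U$ therefore identifies it with the sum of the generalized eigenspaces of $iW_t$ for the eigenvalues inside $\mathcal C$.

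At $t=0$ we have $\Ran\cP_0=\Cm u_r\oplus\ker(T_0+Id)$. The second summand is orthogonal to $\cR_0$ by Proposition \ref{prop:positive}(i). On the other hand $u_r\in\cR_0$, since $(1-\lambda_r^2)u_r=PQu_r$. So the dimension is $1$ at $t=0$.

Nonzero eigenvalues of $iW_t$ are eigenvalues of $T_t$, so they never lie on $\mathcal C$. By (F3), the dimension is $1$ for all $|t|\le t_0$. The unique eigenvalue depends continuously on $t$ and agrees with $\lambda_r(t)$ for small $t$, so we keep that name for it.

This eigenvalue is real. Indeed, $W_t$ is a real operator, and it anticommutes with the orientation-reversing isometry $\phi\mapsto-\phi$. So the antilinear map $f\mapsto\overline{f(\rho,-\phi)}$, which preserves our eigenspace of the rotation, commutes with $iW_t$.

{\bf Step 2: a Taylor expansion uniform in $r$.} Let $N_t=(Id-T_t^2)\cP_t$. By \eqref{eq:PQ} and Proposition \ref{prop:boundary}(iii), its range lies in the line $\cR_t\cap\Ran\cP_t$. So $N_t$ has rank at most $1$ and trace $1-\lambda_r(t)^2$.

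Its first two derivatives at $t=0$ are norm limits of difference quotients, so they have ranks at most $2$ and $3$. The remainder in the second-order Taylor expansion of $N_t$ thus has rank at most $7$. Its norm is at most $C|t|^3$, with $C$ independent of $r$. Taking traces,
\[
\big|\,1-\lambda_r(t)^2-\big(1-\lambda_r^2-\lambda_r\ddot\lambda_r(0)\,t^2\big)\big|\le7C|t|^3,\qquad|t|\le t_0 .
\]

{\bf Step 3: crossing $-1$.} Choose $t_1\in(0,t_0]$ with $\cQ+7Ct_1<0$. As $r\to1$, we have $1-\lambda_r^2\to0$ and $-\lambda_r\ddot\lambda_r(0)\to\cQ$. So we can fix $r<1$ with
\[
\lambda_r(t_1)<-1<\lambda_r(0).
\]
By (F3), the spectral radius of $W$ exceeds $1$ for all metrics near $g_{r,t_1}$.

Now replace $\sigma$ by a $C^\infty$-close real polynomial that is invariant under the rotation by $\pi/3$ and under $\phi\mapsto-\phi$. For $t\in[0,t_1]$ the new metrics are analytic and simple. By (F3), $iW_t$ still has exactly one eigenvalue inside $\mathcal C$. It is real and continuous in $t$, and satisfies the same inequalities at the endpoints. So it equals $-1$ for some $t\in(0,t_1)$.

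The corresponding eigenfunction is smooth and lies in the kernel of $Id+W^2=(Id-iW)(Id+iW)$. The Fredholm alternative and (F3) give the claim for $W^\star$.
\end{proof}

\appendix
\section{The second variation: proof of Proposition \ref{prop:second}}\label{sec:app}

All limits are taken as $r\to1$. Write $u=u_r$, $x=\dot Ju$, $y=\dot J^*u$ and $\epsilon=\|u^+\|$. Since $\lambda_r=(Ju,u)$, we have $\lambda_r=-1+2\epsilon^2$.

By \eqref{eq:xi}, $\xi$ contains only the frequencies $\pm6$ in $\beta$. So $x$ and $y$ lie in $\cO^{-2}\oplus\cO^{10}$. In particular $\dot\lambda_r(0)=(x,u)=0$. The second-order perturbation formula \cite{Kato} gives
\begin{equation}\label{eq:second}
\ddot\lambda_r(0)=(\ddot Ju,u)+2\big((\lambda_r-T)^{-1}\Lambda_-x,\Lambda_-y\big).
\end{equation}

\paragraph{Step 1: the limit of \eqref{eq:second}.} Differentiating $J_t^2=Id$ gives $J\dot J=-\dot JJ$ and $J\ddot J+\ddot JJ=-2\dot J^2$. As $Ju=-u+O(\epsilon)$, the second identity yields
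\[
(\ddot Ju,u)=(x,y)+O(\epsilon).
\]
The first identity gives $x^-=\dot Ju^+$ and $y^-=\dot J^*u^+$. The operators $\dot J$ and $\dot J^*$ are compact on $\cO^4$ and converge in norm. By Lemma \ref{lem:spectrum}(iii),
\begin{equation}\label{eq:small}
\|x^-\|+\|y^-\|=o(\epsilon).
\end{equation}

Let $\sA=\Pi^+\Lambda_-$, acting on $\cO^{-2}\oplus\cO^{10}$. On anti-invariant functions, $\lambda_r-T=2(\epsilon^2-\sA^*\sA)$. By Lemma \ref{lem:spectrum}(i), the spectrum of $\sA^*\sA$ lies in $\{0\}\cup[\frac{1-c_0}2,1]$. So $(\epsilon^2-\sA^*\sA)^{-1}$ has norm $O(\epsilon^{-2})$, and is uniformly bounded on $\Ran\sA^*$.

Insert $\Lambda_-x=\sA^*x^++\Lambda_-x^-$, and likewise for $y$, in the last term of \eqref{eq:second}. By \eqref{eq:small}, all terms containing $x^-$ or $y^-$ tend to zero. What remains is
\[
\big(\sA(\epsilon^2-\sA^*\sA)^{-1}\sA^*x^+,y^+\big)=-(P_{\Ran\sA}\,x^+,y^+)+O(\epsilon^2),
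\]
where $P_{\mathcal V}$ denotes the orthogonal projection onto a subspace $\mathcal V$. The orthogonal complement of $\Ran\sA$ in $\Ran\Pi^+$ is
\[
\cK_r=\{w\in\Pi^+(\cO^{-2}\oplus\cO^{10}):\ S_rw=w\}.
\]
Hence $\ddot\lambda_r(0)=(P_{\cK_r}x,y)+o(1)$.

The space $\cK_r$ is the kernel of $\sA\sA^*$ in $\Ran\Pi^+$. These operators converge strongly and have a uniform spectral gap above $0$. So $P_{\cK_r}\to P_{\cK_1}$ strongly, and
\begin{equation}\label{eq:Q}
\ddot\lambda_r(0)\to\cQ=(P_{\cK_1}\dot Ju_*,\dot J^*u_*).
\end{equation}
From here on, $\dot J$ and $\xi$ denote their limits.

\paragraph{Step 2: the space $\cK_1$.} On $\cO^{-2}$ we have $\|\Pi^+S_1\Pi^+\|\le c_0$, so $\cK_1\subset\cO^{10}$. For $m=10$ and $r=1$, the approximant in \eqref{eq:approx} is a multiple of $z^4$. So $\|\Pi^+S_1w\|\le c_0\|w\|$ if $w\in\cO^{10}$ has modes $\ge9$. This condition has codimension $4$ in $\Pi^+\cO^{10}$. Hence the space of $w\in\Pi^+\cO^{10}$ with $S_1w\in\Pi^+\cO^{10}$ has dimension at most $4$.

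By \eqref{eq:special}, that space contains $pw''$, $p^3w''$, $\mu w''$ and $\mu^3w''$. The first two are invariant and the last two anti-invariant. Therefore
\[
\cK_1=\{k(p)w'':\ k\in\operatorname{span}(p,p^3)\}.
\]
Choose real polynomials $k_1,k_2$ such that $k_1w'',k_2w''$ is an orthonormal basis of $\cK_1$.

\paragraph{Step 3: the matrix elements.} Let $w=k(p)w''$ with $k$ real. Since $Jw=w$ and $Ju_*=-u_*$,
\[
(\dot Jw,u_*)=2\int\xi\,(\partial_\theta w)\,\overline{u_*},\qquad
\overline{(\dot Ju_*,w)}=-2\int\xi\,(\partial_\theta\overline{u_*})\,w .
\]
The integrands are $\pi$-periodic in $\theta$ and supported in $\{|p|\le\frac15\}$, where all the functions are smooth. So we may work in $|\theta|<\frac\pi{12}$. There, put $\vartheta=\beta+\theta/7$ and $\Theta=R^{-3/7}$. Up to positive constants,
\[
w=e^{10i\vartheta}\Theta k,\qquad \overline{u_*}=e^{-4i\vartheta}\Theta\cos\theta .
\]
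The midpoint of the geodesic $(\beta,\theta)$ has polar angle $\vartheta\pm\frac\pi2$. So the limit of $I_0\sigma$ has the form $\hat\sigma(\theta)\cos6\vartheta$, where $\hat\sigma$ is real, even, and linear in $\chi$. With $s'=\frac17$, formula \eqref{eq:xi} becomes
\[
\xi\cos\theta=-3\hat\sigma\sin6\vartheta-\tfrac72\hat\sigma'\cos6\vartheta .
\]
Primes denote derivatives in $\theta$. Integrating in $\beta$, we obtain, with one constant $c>0$ for both formulas,
\begin{align*}
(\dot Jw,u_*)&=-c\int\big(3i\hat\sigma+\tfrac72\hat\sigma'\big)\,\Theta\,\big((\Theta k)'+\tfrac{10i}7\Theta k\big)\,d\theta,\\
\overline{(\dot Ju_*,w)}&=c\int\big(3i\hat\sigma+\tfrac72\hat\sigma'\big)\,\Theta k\,\big(\Theta'-\tfrac{4i}7\Theta-\Theta\tan\theta\big)\,d\theta .
\end{align*}
Discard the odd terms, integrate by parts, and use $7\Theta'/\Theta=18\tan6\theta$. The two expressions become $2ic\,\mathsf a_k$ and $2ic\,(\mathsf a_k-\frac32\mathsf b_k)$, where
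\[
\mathsf a_k=\int\hat\sigma\,\Theta^2\,(k'+9k\tan6\theta)\,d\theta,\qquad
\mathsf b_k=\int\hat\sigma\,\Theta^2\,k\tan\theta\,d\theta
\]
are real linear functionals of $\chi$. By \eqref{eq:Q},
\begin{equation}\label{eq:Qfinal}
\cQ(\chi)=4c^2\sum_{i=1}^2\mathsf a_{k_i}(\chi)\Big(\mathsf a_{k_i}(\chi)-\tfrac32\mathsf b_{k_i}(\chi)\Big).
\end{equation}

\paragraph{Step 4: $\mathsf a_p$, $\mathsf a_{p^3}$ and $\mathsf b_p$ are linearly independent.} For a real, even, analytic function $F$ on $(-\frac14,\frac14)$, define the functional
\[
\mathsf l_F(\chi)=\int\hat\sigma\,\Theta^2F(\sin\theta)\cos\theta\,d\theta .
\]
We claim that $\mathsf l_F=0$ only if $F$ is a polynomial.

First, $\mathsf l_{p^j}=0$ for $j=0,2,4$. Indeed, for $r<1$ the function $\mu p^j\zeta_r^6$ is odd, anti-invariant and has modes $\ge1$, so it is fixed by $T$. By Proposition \ref{prop:positive}(i) it is orthogonal to $U\sigma$. In the limit this gives $\mathsf l_{p^j}=0$.

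Now suppose that $\mathsf l_F=0$ and that $F$ is not a polynomial. After subtracting a polynomial and rescaling, $F=p^j+O(p^{j+2})$ with $j\ge6$ even. View $\Theta^2F(p)\cos6\vartheta$ as a first integral of $g_1$ in the small disk. By symmetry, its integral over the fiber at $(\rho,\phi)$ has the form $\Xi(\rho)\cos6\phi$. Since $\mathsf l_F(\chi)=0$ for all $\chi$, Santal\'o's formula gives $\Xi=0$ on $(0,\frac15)$.

At the point $(\rho,0)$, the unit vector making the angle $\gamma$ with $\partial_\rho$ has $|p|=\rho|\sin\gamma|$, and $\cos6\vartheta\to\cos6\gamma$ as $\rho\to0$. Therefore
\[
\lim_{\rho\to0}\rho^{-j}\,\Xi(\rho)=\int_0^{2\pi}\cos6\gamma\,\sin^j\gamma\,d\gamma=-\frac{2\pi}{2^j}\binom j{j/2-3}\ne0 .
\]
This contradiction proves the claim.

As a function of $p$, $R=1-18p^2+48p^4-32p^6$. It has six simple zeros, all with $|p|>\frac14$, and $R(\pm1)=-1$. For $k\in\operatorname{span}(p,p^3)$ and $d\in\Rm$, we have $\mathsf a_k+d\,\mathsf b_p=\mathsf l_F$ with
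\[
F=\frac{dk}{dp}-\frac32\,\frac kR\,\frac{dR}{dp}+\frac{d\,p^2}{1-p^2}.
\]
If $F$ is a polynomial, the poles at $\pm1$ give $d=0$. The other poles force $k$ to vanish at six points, so $k=0$. This proves the independence.

\paragraph{Step 5: conclusion.} By Step 4 there is $\chi_0$ with $\mathsf a_{k_1}(\chi_0)=\mathsf a_{k_2}(\chi_0)=0$ and $(\mathsf b_{k_1}(\chi_0),\mathsf b_{k_2}(\chi_0))\ne0$. There is also $\chi_1$ with $\mathsf a_{k_i}(\chi_1)=\mathsf b_{k_i}(\chi_0)$ for $i=1,2$. By \eqref{eq:Qfinal},
\[
\cQ(\chi_0+\delta\chi_1)=-6c^2\delta\sum_{i=1}^2\mathsf b_{k_i}(\chi_0)^2+O(\delta^2),
\]
which is negative for small $\delta>0$. \qed

\end{document}
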